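# Modular Functors without Singularities from $C_2$-Cofinite Vertex Operator Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Müller and Woike attach to a vertex operator algebra $V$ an open-closed modular functor $\mathbf\Omega_V$ with singularities: closed surfaces are excluded, and every gluing of circles leaves a puncture behind. We remove both restrictions for every $\mathbb N$-graded $C_2$-cofinite $V$, without assuming rationality, rigidity, simplicity or self-contragredience. More precisely, we construct an anomaly-free open-closed modular functor on all surfaces from which $\mathbf\Omega_V$ is obtained by restricting the bulk labels. Its bulk category is $\bar{\mathcal C}\boxtimes\mathcal C$, where $\mathcal C$ is the category of $V$-modules. Along the way, we prove that the conformal blocks of Frenkel and Ben-Zvi form a modular functor for every such $V$. The proof combines the sewing-factorization theorem of Gui and Zhang with a fragmentation argument for complex structures. For the triplet $\mathcal W_{2,3}$, we show that the change of the bulk category cannot be avoided.

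## 1 Introduction and summary

A modular functor organizes spaces of conformal blocks into mapping class group representations that are compatible with the cutting of surfaces. Müller and Woike [MW26, Theorem 5.4] obtain such a structure $\mathbf\Omega_V$ from a vertex operator algebra $V$ and a cyclic category $\mathscr T$ of $V$-modules. Intervals are labeled by the cocompletion $\mathsf{Rep}(V)$ of $\mathscr T$, and circles by $\int_{\mathbb S^1}\mathsf{Rep}(V)$. The result has *singularities*: it is not defined on closed surfaces, and gluing two circles computes the glued surface with an additional puncture.

Throughout this paper, $V=\bigoplus_{n\ge0}V_n$ is a $C_2$-cofinite vertex operator algebra over $\mathbb C$ of central charge $c$, and $\mathcal C$ is its category of grading-restricted generalized modules. This is a finite ribbon Grothendieck-Verdier category whose dualizing object is the contragredient $V'$ [HLZ, Hua09, ALSW25]. As in [MW26, Proposition 3.8], we take $\mathscr T=\operatorname{Proj}\mathcal C$, so that $\mathsf{Rep}(V)$ is the ind completion of $\mathcal C$. We begin with what is known.

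*The topological approach.* If $\mathcal C$ is a modular category, string-nets remove the singularities, see [MSWY26] and [MW26, Corollary 5.11]. By a recent theorem of McRae [McR26, Theorem 1.3], this applies whenever $V$ is simple and self-contragredient. String-nets, including the twisted ones of [HSS26], need rigid duals. They do not reach the triplets $\mathcal W_{p,q}$ with $p,q\ge2$, which are $C_2$-cofinite [AM10, TW15] but not rigid. Without rigidity, Barkan, Steinebrunner and Zhang [BSZ25] extend open theories to the bordisms in which every component has incoming or free boundary. Closed surfaces remain excluded.

*The geometric approach.* The conformal blocks of [FBZ04] form a modular functor if $V$ is strongly rational [DGT24, DW25]. For arbitrary $C_2$-cofinite $V$, Gui and Zhang prove that sewing converges and that blocks on smooth curves factorize [GZ24, GZ25a, GZ25b]. Nodal curves behave differently [Zha25]. Whether the blocks form a modular functor beyond the strongly rational case is recorded as open in [MW26, Section 1], and we know of no later solution.

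*The goal of this paper.* We prove the following:

- **(A)** The Frenkel-Ben-Zvi blocks of $V$ form a modular functor $\mathfrak F_V$ whose genus zero part is $\mathcal C$ (Theorem 6.1). For simple self-contragredient $V$, it is Lyubashenko's modular functor (Corollary 6.2).
- **(B)** The singularities of $\mathbf\Omega_V$ can be removed (Theorem 6.3).
- **(C)** For $\mathcal W_{2,3}$, this is impossible if one keeps $\int_{\mathbb S^1}\mathsf{Rep}(V)$ on the circle, because the pairing on this category is degenerate (Theorem 7.1). Its non-degeneracy beyond the finite rigid case is left open in [MW26, Remark 5.8].

In the statement of the main result, $\widehat\Sigma$ is the double of $\Sigma$ along its free boundary, and $t^*$ is the weak dual of $t\in\mathscr T$ from [MW26].

**Theorem 6.3** (Modular functor without singularities). *There is an open-closed modular functor $\mathbf\Theta_V$ that assigns to every compact oriented surface $\Sigma$ with $n\ge0$ parametrized intervals and $m\ge0$ parametrized circles, closed surfaces included, a right exact functor*
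$$\mathbf\Theta_V(\Sigma;-):\mathcal C^{\boxtimes n}\boxtimes(\bar{\mathcal C}\boxtimes\mathcal C)^{\boxtimes m}\longrightarrow\mathsf{vect}$$
*with a linear action of $\mathsf{Map}(\Sigma)$. It has the following properties:*

1. *Excision holds for intervals and for circles. In particular, if $\Sigma'$ arises by gluing two circles of $\Sigma$, with no puncture added, then*
$$\mathbf\Theta_V(\Sigma';-)\cong\int^{t,u\in\mathscr T}\mathbf\Theta_V(\Sigma;\dots,t^*\boxtimes u^*,\dots,t\boxtimes u,\dots).$$
2. *$\mathbf\Theta_V(\Sigma;-)\cong\mathfrak F_V(\widehat\Sigma;-)$ as projective representations of $\mathsf{Map}(\Sigma)$.*
3. *After ind completion, the open sectors of $\mathbf\Theta_V$ and $\mathbf\Omega_V$ are equivalent. Moreover, there is a cocontinuous functor $j:\int_{\mathbb S^1}\mathsf{Rep}(V)\to\overline{\mathsf{Rep}(V)}\boxtimes\mathsf{Rep}(V)$ with*
$$\mathbf\Omega_V(\Sigma;X_1,\dots,X_n,Y_1,\dots,Y_m)\cong\mathbf\Theta_V(\Sigma;X_1,\dots,X_n,jY_1,\dots,jY_m)$$
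*whenever the left hand side is defined, compatibly with the mapping class group actions and both excision isomorphisms of $\mathbf\Omega_V$.*

This strengthens [MW26, Theorem 5.4] in the $C_2$-cofinite case. We make no claim about other cyclic categories.

*The construction.* The main analytic input is the work of Gui and Zhang, and we need it only for individual smooth curves. If two complex structures differ only inside a disk, then cutting out this disk identifies their spaces of blocks. A partition of unity breaks any change of complex structure into such steps, and we show that the result is independent of all choices. Since the steps are local, they are compatible with sewing.

Several ideas are borrowed. Segal [Seg04] argued that sewing isomorphisms force a projectively flat connection; his argument is infinitesimal. Fragmentation of diffeomorphisms goes back to Palis and Smale [PS70], and related local arguments are used for conformal nets in [BDH17]. The genus zero anomaly is due to Huang [Hua97]. Its cancellation by a power of an invertible theory appears in [Seg04, AU07], and the real determinant line in [KS07]. The use of the double is standard, see [FRS02].

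## 2 Conformal blocks as a sewing system

In this section, we fix a model for surfaces and put the results of Gui and Zhang into the form that we need.

### 2.1 A reminder on open-closed surfaces

A *chiral surface* is a compact oriented smooth surface $X$ with a collar at each boundary circle, i.e. the germ of an oriented coordinate $z$ with values in $\{1\le|z|<1+\varepsilon\}$. Two circles are sewn by $zz'=1$. The mirror image $\bar X$ has the opposite orientation and the collar coordinates $-\bar z$.

We describe an *open-closed surface* $\Sigma$ through its double. This is a chiral surface $\widehat\Sigma=\Sigma\cup\sigma\Sigma$ with an involution $\sigma$ that identifies $\widehat\Sigma$ with its mirror image. The fixed locus $\Sigma\cap\sigma\Sigma$ is the free boundary. A $\sigma$-invariant boundary circle yields a parametrized interval, and in its collar we require $\Sigma$ to be the half $\operatorname{Re}z\ge0$. A pair of exchanged circles yields a parametrized circle. Chiral surfaces are the case without free boundary, with $\widehat X=\bar X\sqcup X$.

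Sewings, diffeomorphisms and isotopies of $\Sigma$ are $\sigma$-equivariant ones of $\widehat\Sigma$ that respect the half and the collars. Since collars and smooth doubles are contractible choices, the groupoids of surfaces and mapping classes model the open-closed surface operad of [MSWY26, Section 3].

A *complex structure* on $\Sigma$ is one on $\widehat\Sigma$, inducing the orientation, for which the collars are holomorphic and $\sigma$ is antiholomorphic. We say that $\Sigma$ has *genus zero* if all components of $\widehat\Sigma$ do.

### 2.2 Sewing systems

Let $\mathcal A$ and $\mathcal B$ be finite categories with symmetric copairings.

**Definition 2.1.** A *sewing system* $F$ assigns to each open-closed Riemann surface $\Sigma$ with $n$ intervals and $m$ circles a right exact functor $F(\Sigma):\mathcal A^{\boxtimes n}\boxtimes\mathcal B^{\boxtimes m}\to\mathsf{vect}$, subject to the following:

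- $F$ is functorial for biholomorphisms, which may permute the slots, and symmetric monoidal for disjoint unions.
- For each unordered pair of intervals or of circles, with sewn surface $\Sigma^\#$, there is an isomorphism between $F(\Sigma^\#)$ and $F(\Sigma)$ with the copairing inserted. These isomorphisms are natural, respect disjoint unions, and commute for disjoint pairs.

We also use *chiral* and *genus zero* sewing systems, in which only the corresponding surfaces and the sewings between them are allowed. A *line system* is a sewing system with label categories $\mathsf{vect}$ and one-dimensional values.

No continuity in the complex structure is required. If biholomorphisms are replaced by arbitrary mapping classes, Definition 2.1 becomes that of a modular algebra over the open-closed surface operad. Such an algebra is an *open-closed modular functor* if the strip and the cylinder are pairings dual to the copairings.

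**Remark 2.2.** In a modular algebra, the cylinder defines an endofunctor $C$ of $\mathcal B$. Absorbing a cylinder gives isomorphisms $\rho:F(\Sigma)C\to F(\Sigma)$, and in particular $\rho_0:CC\to C$. Since sewings commute, $\rho C=F(\Sigma)\rho_0$.

Suppose that $C$ is an equivalence. Then $\rho_0=C\epsilon$ for a unique $\epsilon:C\cong\mathrm{id}$. Canceling $C$ gives first $\rho_0=\epsilon C$ and then $\rho=F(\Sigma)\epsilon$. The same holds for the strip. Hence the unit condition follows once these two endofunctors are equivalences.

### 2.3 The theorems of Gui and Zhang

The category $\mathcal C^{\boxtimes n}$ is the category of $V^{\otimes n}$-modules [McR23]. For a compact Riemann surface $X$ with $n$ marked points and local coordinates, and $W\in\mathcal C^{\boxtimes n}$, let $\mathsf{Bl}(X;W)\subset W^*$ be the space of conformal blocks [FBZ04, GZ24].

Let $\mathfrak N$ be the sphere with marked points $\infty,0$ and coordinates $1/z,z$. Then $\mathsf{Bl}(\mathfrak N;N'\boxtimes M)=\operatorname{Hom}_V(M,N)$.

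**Theorem 2.3** ([GZ24, GZ25a]; for this form of (4), see [GZ25b, Introduction]). *Assume that all surfaces below have a marked point on each component.*

1. *The contravariant functor $\mathsf{Bl}(X;-)$ is left exact, has finite-dimensional values, and is multiplicative for disjoint unions.*
2. *(Propagation.) If a point labeled by $V$ is added, inserting the vacuum vector there is an isomorphism between the spaces of blocks.*
3. *(Convergence.) Let $r$ pairs of points be labeled by $M\in\mathcal C^{\boxtimes r}$ and $M'$. Suppose that their coordinates map disjoint neighborhoods, free of other marked points, onto disks whose radii have product $\varrho_k$ for the $k$-th pair. For a block $\psi$ and homogeneous dual bases $e_a,e^a$, the series*
$$\textstyle\sum_a\psi\big(w\otimes q_1^{L_0^{(1)}}\cdots q_r^{L_0^{(r)}}e_a\otimes e^a\big),$$
*grouped by weights, converges absolutely for $0<|q_k|<\varrho_k$ to a block on the surface sewn with the parameters $q_k$. We call the value at $q_k=1$ the contraction.*
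4. *(Factorization.) Let $\Delta=\int_{M\in\mathcal C}M\boxtimes M'$. The functor $\mathsf{Bl}(\mathfrak N;-)$ is represented by a block $\omega$ on $\Delta'$ that pulls back to the evaluation on each $M'\boxtimes M$. If $X^\#$ arises by sewing two points of $X$, then contraction with $\omega$ is an isomorphism*
$$\mathsf{Bl}(X;W\boxtimes\Delta)\longrightarrow\mathsf{Bl}(X^\#;W).$$

We turn a chiral Riemann surface into a pointed one by capping off each circle with the disk $|z|\le1$. The local coordinates then extend to disjoint disks of radius greater than one.

**Proposition 2.4.** *The functors $E(X)=\mathsf{Bl}(X;-)^*$ form a chiral sewing system with label category $\mathcal C$ and copairing $\Delta$.*

*Proof.* To treat closed components, choose a finite set of auxiliary points with coordinates that meets all of them, and label these points by $V$. By propagation, the spaces for two disjoint choices are identified through their union. These identifications are transitive for three pairwise disjoint choices. Any finitely many choices are disjoint from a further one, so the space is canonically independent of the choice. Inserting vacuum vectors commutes with contraction. Taking the auxiliary points off the seams therefore extends Theorem 2.3 to all surfaces.

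The automorphism $z\mapsto1/z$ of $\mathfrak N$ and the universal property of $\omega$ make $\Delta$ symmetric. With this structure, the isomorphism in Theorem 2.3(4) does not depend on the order of the two circles. It is natural and respects disjoint unions by construction.

For two disjoint pairs, the two composites are iterated sums of the series that sews $X$ to $\mathfrak N\sqcup\mathfrak N$. They agree by absolute convergence. ∎

The copairing $\Delta$ is dual to $\kappa(M,N)=\operatorname{Hom}_V(M,N')^*$, and $\Delta\cong\int^{t\in\mathscr T}t^*\boxtimes t$ [MW26, Proposition 3.5].

If a block has labels $M$ and $M'$ at two circles, then pulling it back along $\Delta\to M\boxtimes M'$ and sewing gives its ordinary contraction. We regard a block with one *outgoing* label $N'$ and *incoming* labels $M_i$ as a map $M_1\boxtimes\dots\boxtimes M_n\to(N')^*$, and refer to this contraction as *composition*.

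## 3 The conformal anomaly and its cancellation

We now determine how the blocks of disks behave under sewing. This produces a scalar anomaly, which we cancel in genus zero and on doubles.

### 3.1 Vacuum blocks in genus zero

Let $X$ be a connected chiral Riemann surface of genus zero with one outgoing and $n\ge0$ incoming circles. Choose a coordinate $z$ on the capped surface in which the outgoing point is $\infty$, with local coordinate $1/z+O(z^{-2})$. Let $z_1,\dots,z_n$ be the incoming points. The *vacuum block* is
$$Y_X(v_1,\dots,v_n)=\mathcal U_0\,Y(\mathcal U_1v_1,z_1)\cdots Y(\mathcal U_nv_n,z_n)\mathbf 1.\tag{3.1}$$
Here the matrix coefficients are continued to rational functions, and
$$\textstyle\mathcal U_0=\exp\big(\sum_{k>0}a_{0k}L_{-k}\big),\qquad\mathcal U_i=\exp\big(\sum_{k>0}a_{ik}L_k\big)a_{i0}^{L_0}$$
are the usual coordinate change operators [Hua97, FBZ04].

By propagation, $Y_X$ is universal: the blocks with incoming labels $V$ and outgoing label $N'$ are exactly the $f\circ Y_X$ with $f\in\operatorname{Hom}_V(V,N)$. One recovers $f(\mathbf1)$ as the weight zero component of the value on vacuum vectors. In particular, $Y_X$ does not depend on $z$.

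The next lemma is a form of Huang's sewing identity [Hua97]. We include a short proof. It uses the $E_8$ lattice vertex operator algebra $U$, which is $C_2$-cofinite, has central charge $8$, and has module category $\mathsf{vect}$.

**Lemma 3.1.** *Let $T$ be a decomposition of $X$ into pieces sewn along a tree. In each piece, let the circle leading to the outgoing circle of $X$ be outgoing. There is a number $\Gamma(T)\in\mathbb C$, independent of $V$, such that:*

1. *The composite of the vacuum blocks of the pieces is $e^{c\Gamma(T)}Y_X$.*
2. *$\Gamma(\bar T)=\overline{\Gamma(T)}$.*
3. *If $T$ has one seam, then $\Gamma(T)$ depends only on the unordered pair of disks obtained by capping off all other circles of the two pieces. It vanishes if one of the two local coordinates at the seam is a Möbius transformation.*

*Proof.* Formula (3.1) makes sense for every $\mathbb N$-graded vertex operator algebra. It is compatible with tensor products and with homomorphisms preserving the conformal vector.

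Apply it to the universal Virasoro vertex operator algebra $\mathsf{Vir}_c$. Compose the vacuum blocks with $q^{L_0}$ inserted at every seam, evaluate on vacuum vectors, and take the weight zero component. The result is $g_c(q)\mathbf1$ for a formal series $g_c(q)\in1+q\,\mathbb C[c][[q]]$. The homomorphism $\mathsf{Vir}_{c+c'}\to\mathsf{Vir}_c\otimes\mathsf{Vir}_{c'}$ gives $g_{c+c'}=g_cg_{c'}$. Hence $g_c=\exp(c\,\Gamma(q))$ for a series $\Gamma(q)\in q\,\mathbb C[[q]]$.

By means of $\mathsf{Vir}_c\to V$, the same computation in $V$ gives the same series. Theorem 2.3(3) shows that it converges near the closed unit disk and that the composite at $q=1$ is a block. By universality, this block is $g_c(1)Y_X$.

For $U$, we have $\Delta=U\boxtimes U'$. Composition is therefore the isomorphism of Theorem 2.3(4), and $g_8(1)\ne0$. For $0<|q|\le1$, inserting $q^{L_0}$ amounts to rescaling the coordinates at the seams, so $g_8(q)\ne0$ as well. Thus $\Gamma(q)=\frac18\log g_8(q)$ converges near the closed unit disk. Setting $\Gamma(T)=\Gamma(1)$ proves (1).

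For real $c$, the algebra $\mathsf{Vir}_c$ is defined over $\mathbb R$. Passing to the mirror image replaces (3.1) by its complex conjugate, up to a factor $(-1)^{L_0}$ in every slot. These factors cancel at the seams, which proves (2).

For (3), let $D_1,D_2$ be the two disks. Let $(-,-)$ be the symmetric form on $\mathsf{Vir}_c$ with $L_k$ adjoint to $L_{-k}$ and $(\mathbf1,\mathbf1)=1$. On vacuum vectors, the inner piece gives $Y_{D_2}$. The weight zero component of the outer piece is the functional $v\mapsto(\mathbf1,\mathcal U_iv)=(Y_{D_1},v)$, where $i$ is the slot of the seam and we have used the Möbius invariance of $\mathbf1$. Thus
$$g_c(q)=(Y_{D_1},q^{L_0}Y_{D_2}),$$
which is symmetric in the two disks. For a Möbius coordinate, $Y_D=\mathbf1$, so that $g_c=1$. ∎

### 3.2 Disk structures

A *cell* is a Riemann surface that is either a disk bounded by a parametrized circle, or a *half-disk*, i.e. a disk with one parametrized interval.

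**Definition 3.2.** A *disk structure* on a sewing system $F$ is a transitive family of isomorphisms $t_{D,D'}:F(D)\to F(D')$ between cells of the same kind, such that $t_{D,D'}=F(f)$ whenever $f:D\to D'$ is a biholomorphism.

Suppose that sewing a cell $D$ into a surface $P$ gives a cell $P\cup D$. Then $t_{D,D'}$ induces an isomorphism $F(P\cup D)\to F(P\cup D')$. The disk structure is *local* if this isomorphism always equals $t_{P\cup D,P\cup D'}$. It is *projectively local* if this holds up to a non-zero scalar.

We consider two modifications of $E$.

First, let $E_0$ have the same functors as $E$ on chiral surfaces of genus zero, but multiply the sewing of blocks along each seam by $e^{-c\Gamma}$. By Lemma 3.1(3), this factor does not require the choice of an outgoing circle. If the sewn surface is closed, we remove a small disk to define it.

Second, let $\lambda(X)$ be the space of blocks of $U$ with all labels $U$. Cutting $X$ into pieces of genus zero shows that $\lambda(X)$ is a line. For a line $\ell$ and $s\in\mathbb C$, let $|\ell|^s$ be the line spanned by symbols $|x|^s$ for $0\ne x\in\ell$, subject to $|ax|^s=|a|^s|x|^s$. This is a symmetric monoidal operation on lines and their isomorphisms. For an open-closed Riemann surface $\Sigma$, set
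$$G(\Sigma;-)=\Big(\mathsf{Bl}(\widehat\Sigma;-)\otimes|\lambda(\widehat\Sigma)|^{-c/8}\Big)^*.\tag{3.2}$$
By Proposition 2.4 for $V$ and for $U$, this is a sewing system with label categories $\mathcal C$ and $\mathcal C\boxtimes\mathcal C$.

**Proposition 3.3.**

1. *$E$ has a projectively local disk structure, which is local if $c=0$.*
2. *$E_0$ is a genus zero chiral sewing system with a local disk structure.*
3. *$G$ has a local disk structure.*
4. *In genus zero, $G(\Sigma)=E_0(\widehat\Sigma)\otimes\mu(\Sigma)$ for a line system $\mu$. Both factors have local disk structures whose product is that of $G$.*

*Proof.* For a disk $D$, the functor $\mathsf{Bl}(D;-)$ is represented by $V'$, with universal block $Y_D$. Define $t_{D,D'}$ by matching $Y_D$ with $Y_{D'}$. The induced isomorphism for $P\cup D$ and $P\cup D'$ matches
$$Y_P\circ Y_D=e^{c\Gamma}Y_{P\cup D}\qquad\text{with}\qquad Y_P\circ Y_{D'}=e^{c\Gamma'}Y_{P\cup D'}.$$
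By the Yoneda Lemma, it differs from $t_{P\cup D,P\cup D'}$ by the ratio of these two scalars. This proves (1).

For two seams in one component, Lemma 3.1(1) shows that the product of the correction factors is $e^{-c\Gamma(T)}$ in either order. So $E_0$ is a sewing system. In it, vacuum blocks compose to vacuum blocks, which gives (2).

For $G$, match the elements $Y_{\widehat D}\otimes|Y^U_{\widehat D}|^{-c/8}$, taking the product over both components if $D$ is a disk. On sewing $D$ into $P$, the corresponding elements compose up to the factor
$$e^{c\Gamma}\,|e^{8\Gamma}|^{-c/8}=e^{c(\Gamma-\operatorname{Re}\Gamma)},\tag{3.3}$$
where $\Gamma$ belongs to the doubled decomposition.

If $P\cup D$ is a disk, then $\Gamma$ has the form $\Gamma(T)+\Gamma(\bar T)$. If it is a half-disk, the doubled decomposition is isomorphic to its mirror image by a map preserving the outgoing circle. In both cases $\Gamma$ is real by Lemma 3.1(2). So (3.3) equals one, proving (3).

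For (4), let $\mu(\Sigma)^*=|\lambda(\widehat\Sigma)|^{-c/8}$, with sewing multiplied by $e^{c\Gamma}$ for each seam of the double. Its disk structure is local by (3.3). That of $\Sigma\mapsto E_0(\widehat\Sigma)$ is local as in (2). ∎

## 4 From Riemann surfaces to mapping classes

In this section, $F$ is any sewing system with a local disk structure. It may be chiral, of genus zero, or both. We prove that $F$ is automatically topological. If the disk structure is only projectively local, all statements and proofs hold with isomorphisms taken up to non-zero scalars.

### 4.1 Elementary transport

A *patch* $O\subset\Sigma$ is the relative interior of an embedded closed disk, or of an embedded closed half-disk with its diameter on the free boundary, that avoids the parametrized boundary.

Let $J,J'$ be complex structures that agree outside a compact subset $K$ of a patch $O$. The Riemann mapping theorem, applied equivariantly on the double if necessary, identifies $(O,J)$ with the unit disk or its right half. Cutting along $|z|=r$, for $r$ close to $1$, gives
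$$(\Sigma,J)=\Sigma_0\cup D,\qquad(\Sigma,J')=\Sigma_0\cup D',$$
with cells containing $K$ in their interior. Sewing and $t_{D,D'}$ yield the *elementary transport*
$$\tau^O_{J,J'}:F(\Sigma,J)\longrightarrow F(\Sigma,J').$$

Relative to a fixed complex structure, all others are described by Beltrami coefficients of pointwise norm less than one. We can therefore form convex combinations of complex structures, with $\sigma$-invariant smooth functions as coefficients.

**Lemma 4.1.**

1. *$\tau^O_{J,J'}$ does not depend on the cell that is cut out.*
2. *$\tau^O_{J',J''}\circ\tau^O_{J,J'}=\tau^O_{J,J''}$.*
3. *Elementary transports in disjoint patches commute.*
4. *$\tau^O_{J,J'}$ does not depend on $O$.*

*Proof.* Any two cells in $O$ lie in the interior of a third. For nested cells, the two transports agree because the disk structure is local and sewings commute. This proves (1). It also shows that $\tau^O=\tau^{O'}$ if $O\subset O'$.

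For (2), use one cell for all three structures and the transitivity of $t$. For (3), cut out both cells and use that sewings commute.

For (4), let $J,J'$ agree outside a compact set $K\subset O\cap O'$. Choose a partition of unity near $K$ subordinate to patches $O_i\subset O\cap O'$. It leads from $J$ to $J'$ in finitely many steps, each supported in one $O_i$. By (2) and the case of nested patches, both $\tau^O_{J,J'}$ and $\tau^{O'}_{J,J'}$ equal the composite of the $\tau^{O_i}$. ∎

### 4.2 The descent theorem

**Theorem 4.2.** *The functoriality of $F$ extends uniquely from biholomorphisms to all mapping classes between Riemann surfaces in such a way that the identity map $(\Sigma,J)\to(\Sigma,J')$ acts by the elementary transport whenever the latter is defined. The extension is compatible with disjoint unions and sewing.*

*Proof. Step 1: Transport between arbitrary complex structures.* Let $\mathcal J$ be a finite set of complex structures on $\Sigma$. They agree outside a compact set $K$ that avoids the parametrized boundary.

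Choose a partition of unity $\rho_1,\dots,\rho_N$ near $K$, with $\rho_i$ compactly supported in a patch $O_i$. We require that any two $O_i$ are disjoint or lie in a common patch. To achieve this, cover $K$ by patches with Lebesgue number $\delta$, and take patches $O_i$ that meet $K$ and have diameter less than $\delta/2$.

For $s\in\mathcal J^N$, let $J_s$ be $\sum_i\rho_is_i$ near $K$, and the common complex structure elsewhere. Changing the $i$-th entry of $s$ changes $J_s$ only inside $O_i$, so it gives an elementary transport.

By Lemma 4.1, these transports are transitive in each entry. Changes of two different entries commute: use (3) if the patches are disjoint, and (2) and (4) in a common patch otherwise. These relations present the indiscrete groupoid on $\mathcal J^N$ as a product of $N$ indiscrete groupoids. We thus obtain a transitive family of isomorphisms between all $F(\Sigma,J_s)$. The constant tuples give a transitive family $\tau^\rho_{J,J'}$ for $J,J'\in\mathcal J$.

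*Step 2: Independence of the partition.* If $\rho'$ is a second partition as in Step 1, then so is $(\rho_i\rho'_k)_{i,k}$. Its entries may be changed from $J$ to $J'$ in any order. By Lemma 4.1(2) and (4), grouping the changes by $i$ gives $\tau^\rho_{J,J'}$, while grouping them by $k$ gives $\tau^{\rho'}_{J,J'}$.

We therefore have a canonical transitive family $\tau_{J,J'}$. If $J$ and $J'$ agree outside a compact subset of a patch, so do all intermediate structures. Then $\tau_{J,J'}$ is the elementary transport.

*Step 3: Mapping classes.* For a diffeomorphism $f:(\Sigma,J)\to(\Sigma',J')$, define $F(f)$ as the action of the biholomorphism $(\Sigma,J)\to(\Sigma',f_*J)$ followed by $\tau_{f_*J,J'}$. This formula is forced, which proves uniqueness. It is functorial because $\tau$ is natural.

Let $f$ be an automorphism of $\Sigma$ with compact support in a patch, and cut out a cell around its support. By Definition 3.2, the biholomorphism $f:(\Sigma,J)\to(\Sigma,f_*J)$ acts by $\tau_{J,f_*J}$. Hence $F(f)$ is the identity of $F(\Sigma,J)$.

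Every diffeomorphism isotopic to the identity is a product of such maps. Indeed, after subdividing the isotopy, we may assume that $f=\exp(v)$ for an invariant metric and a $C^1$-small invariant vector field $v$. For a partition of unity as above, the maps $f_i=\exp((\rho_1+\dots+\rho_i)v)$ are diffeomorphisms, and $f_{i-1}^{-1}f_i$ is supported in $O_i$. Thus $F(f)$ depends only on the mapping class.

*Step 4: Sewing.* A patch of $\Sigma$ is also a patch of $\Sigma^\#$. Since sewings commute, the sewing isomorphism intertwines the elementary transports in this patch. It therefore intertwines all $\tau_{J,J'}$, and by naturality all $F(f)$. The same argument applies to disjoint unions. ∎

By uniqueness, the extension commutes with tensoring by line systems and with passing to doubles.

## 5 The genus zero part

The blocks of a round annulus are isomorphic to those of $\mathfrak N$. Hence Theorem 4.2 and Remark 2.2 make $E_0$ a cyclic algebra over the genus zero surface operad, i.e. a cyclic framed $E_2$-algebra in finite categories.

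Such algebras are equivalent to ribbon Grothendieck-Verdier categories, see [MW23, Theorem 5.13] and [MW26, Remark 3.6]. We now identify the one that we have obtained. The dictionary between genus zero blocks and intertwining operators is known, see [HLZ, Mor22]. What needs proof is that our transport agrees with analytic continuation.

### 5.1 Möbius annuli

Let $\mathsf R$ be the set of $(b,t,a)\in\mathbb C^3$ for which
$$g(z)=b+\frac{e^tz}{1-az}$$
maps the closed unit disk into the open one. This forces $|a|,|b|<1$ and $\operatorname{Re}t<0$. For fixed $a$, $b$ and $\operatorname{Im}t$, the allowed values of $\operatorname{Re}t$ form a half-line, so $\mathsf R$ is contractible.

Removing the image of the open disk under $g$ from the closed disk leaves an annulus with the universal block
$$e^{bL_{-1}}e^{tL_0}e^{aL_1}:M\longrightarrow(M')^*.\tag{5.1}$$
A path in $\mathsf R$ to the half-line $\{(0,t,0):t<0\}$ identifies this annulus with the standard cylinder up to isotopy. By Remark 2.2, the blocks (5.1) thus determine an element $\chi(b,t,a)$ of the abelian group $\operatorname{Aut}(\mathrm{id}_{\mathcal C})$.

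**Lemma 5.1.** *$\chi(b,t,a)$ is the identity. Consequently, composing a block with (5.1) is the transport along the mapping class that absorbs the annulus.*

*Proof.* Sewing annuli makes $\mathsf R$ a semigroup, with
$$(b,t,a)(b',t',a')=\Big(b+\frac{e^tb'}{1-ab'},\ t+t'-2\log(1-ab'),\ a'+\frac{e^{t'}a}{1-ab'}\Big).\tag{5.2}$$
The blocks (5.1) compose by the same law, because of the $\mathfrak{sl}_2$-identity
$$e^{aL_1}e^{b'L_{-1}}=e^{b'L_{-1}/(1-ab')}\,(1-ab')^{-2L_0}\,e^{aL_1/(1-ab')}.$$
No correction factor appears, by Lemma 3.1(3). So $\chi$ is a homomorphism to an abelian group, which we write additively.

Put $\chi(t)=\chi(0,t,0)$ and $d(b,t,a)=\chi(b,t,a)-\chi(t)$. Multiplication by $(0,s,0)$ on either side gives
$$d(b,t,a)=d(e^sb,t+s,a)=d(b,t+s,e^sa)\qquad\text{for }\operatorname{Re}s<0.\tag{5.3}$$
Hence $d(b,t,0)$ has the same value $d_0$ for all $t$ and all $b\ne0$. A generic product of two such elements gives $2d_0=d_0$, so $d(b,t,0)=0$. In the same way, $d(0,t,a)=0$.

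To compute $d(b,t,a)$, we may assume by (5.3) that $a$, $b$ and $e^t$ are small. Then $(b,t,a)=(b,t/2,0)(0,t/2,a)$, and so $d=0$.

Now (5.2) gives $\chi(t+t')=\chi(t+t'-2\log(1-ab'))$ for $t,t'\ll0$ and all small $a,b'$. Therefore $\chi(s)=0$ for all small $s$ with $\operatorname{Re}s<0$. These elements generate the left half-plane, so $\chi=0$. The last assertion is the identity $\rho=F(\Sigma)\epsilon$ of Remark 2.2. ∎

### 5.2 Comparison with the Huang-Lepowsky-Zhang structure

**Proposition 5.2.** *The ribbon Grothendieck-Verdier category defined by $E_0$ is $\mathcal C$ with the braided monoidal structure of [HLZ], the balancing $e^{2\pi iL_0}$ and the dualizing object $V'$.*

*Proof.* Let $X$ be the complement in the unit disk of two little disks $z\mapsto z_i+e^{t_i}z$. Fix $t_1$, $t_2$ and a logarithm of $z_1-z_2$. To an intertwining operator $\mathcal Y$ associate the block
$$\mathcal Y_X(w_1,w_2)=e^{z_2L_{-1}}\,\mathcal Y(e^{t_1L_0}w_1,z_1-z_2)\,e^{t_2L_0}w_2.$$
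The blocks at the points $\infty,z,0$ are the $P(z)$-intertwining maps, and these correspond bijectively to intertwining operators [HLZ, Proposition 4.8]. By a change of coordinates, $\mathcal Y\mapsto\mathcal Y_X$ is a bijection onto the blocks of $X$.

Sew annuli $(b,t,0)$ into the incoming circles of $X$, and call the result $X'$. The $L_{-1}$-derivative and $L_{-1}$-commutator formulas show that composition with (5.1) sends $\mathcal Y_X$ to $\mathcal Y_{X'}$. By Lemma 5.1, this is the transport from $X$ to $X'$. Two nearby configurations have a common such $X'$. Hence the transport along any path of configurations preserves the family $\mathcal Y_X$.

It follows that the monoidal product defined by $E_0$ corepresents intertwining operators, so it is the fusion product. Its associator is the transport within the contractible space of real configurations of three disks in a fixed order.

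To compute it, take small disks at $r_1,r_2,0$, where $0<r_1-r_2<r_2<r_1<\frac12$. Their complement can be cut along a round circle about $0$ enclosing $r_2$ but not $r_1$. It can also be cut along a round circle about $r_2$ enclosing $r_1$ but not $0$. By the $L_0$-conjugation formula, the composed blocks are
$$\mathcal Y_1(w_1,r_1)\mathcal Y_2(w_2,r_2)w_3\qquad\text{and}\qquad\mathcal Y^1(\mathcal Y^2(w_1,r_1-r_2)w_2,r_2)w_3,$$
up to the same rescaling of the $w_i$. The associator therefore matches a product with an iterate exactly when the two are equal. This is the defining property of the associator of [HLZ].

The round disk gives the unit $V$ with the block $\mathbf1$. By Lemma 5.1, the left unitor corresponds to the module vertex operator. A half turn of $z_1-z_2$ sends $\mathcal Y$ to $(w_2,w_1)\mapsto e^{zL_{-1}}\mathcal Y(w_1,e^{\pi i}z)w_2$, which defines the braiding. The rotation $t\mapsto t+2\pi i$ gives the balancing $e^{2\pi iL_0}$. Finally, $E_0(D)=\operatorname{Hom}_V(-,V')^*$ for a disk $D$, so the dualizing object is $V'$. ∎

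## 6 Modular functors without singularities

We now apply the descent theorem to $E$ and to $G$.

### 6.1 The chiral modular functor

**Theorem 6.1.** *The duals of the Frenkel-Ben-Zvi spaces of conformal blocks of $V$ form a modular functor $\mathfrak F_V$. More precisely, they form a modular algebra over a central extension of the closed surface operad by scalars. The extension splits in genus zero, and the genus zero part is the ribbon Grothendieck-Verdier category $\mathcal C$. If $c=0$, no extension is needed.*

*Proof.* By Proposition 3.3(1) and Theorem 4.2, a mapping class $f:X\to X'$ gives an isomorphism $E(f)$, defined up to a scalar and compatible with composition and sewing.

Let $\mathcal Q$ have connected chiral Riemann surfaces as operations, and pairs $(f,\phi)$ with $\phi\in\mathbb C^\times E(f)$ as morphisms. Sewing makes $\mathcal Q$ a modular operad, and $(f,\phi)\mapsto\phi$ makes $E$ a $\mathcal Q$-algebra. The automorphism group of $X$ in $\mathcal Q$ is a central extension of $\mathsf{Map}(X)$ by $\mathbb C^\times$, or by the trivial group if $E(X)=0$.

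The structure maps of $E_0$ are scalar multiples of those of $E$. They define a section over genus zero, and Proposition 5.2 identifies the restriction along it. If $c=0$, the disk structure of $E$ is local, so $E(f)$ is defined without ambiguity. ∎

**Corollary 6.2** (based on [McR26, BW26]). *If $V$ is also simple and self-contragredient, then $\mathfrak F_V$ is equivalent to Lyubashenko's modular functor for $\mathcal C$.*

*Proof.* The category $\mathcal C$ is modular by [McR26, Theorem 1.3]. Let $\mathbb F$ be the image of $\Delta$ under the fusion product. The epimorphism $\Delta\to V\boxtimes V'$ gives an epimorphism $\mathbb F\to V$. The space $\operatorname{Hom}_V(\mathbb F^{\otimes g},V')$ of vacuum blocks in genus $g$ is therefore non-zero.

Hence $\mathcal Q$ is an extension by $\mathbb C^\times$ on every connected surface, and sewing in a disk induces the identity of $\mathbb C^\times$. Thus $\mathfrak F_V$ is a modular functor in the sense of Brochier and Woike. They prove that a modular functor is determined up to equivalence by its genus zero part, and that for a modular category it is Lyubashenko's [BW26]. ∎

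### 6.2 Removal of the singularities

**Theorem 6.3** (Modular functor without singularities). *The sewing system $G$ of (3.2) extends to an open-closed modular functor $\mathbf\Theta_V$ with linear mapping class group actions. It has the properties (1)–(3) stated in the introduction.*

*Proof.* By Proposition 3.3(3) and Theorem 4.2, $G$ extends to a modular algebra $\mathbf\Theta_V$ over the full open-closed surface operad. The strip and the cylinder double to one and two annuli. Their endofunctors are thus equivalences, and $\mathbf\Theta_V$ is an open-closed modular functor by Remark 2.2. We write $\bar{\mathcal C}\boxtimes\mathcal C$ for the circle category because its first factor labels the mirror circle.

Property (1) is the sewing isomorphism combined with $\Delta\cong\int^{t\in\mathscr T}t^*\boxtimes t$.

For (2), note that $G(\Sigma)$ is $E(\widehat\Sigma)$ tensored with a line. Their elementary transports agree up to scalars, and hence so do the actions of all mapping classes.

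For (3), we first restrict to disks with parametrized intervals, which gives a cyclic associative algebra. Doubling these disks is the map of cyclic operads along which one forgets braiding and balancing. By Propositions 3.3(4) and 5.2, the restriction of $\mathbf\Theta_V$ is therefore the product of the cyclic associative algebra underlying $\mathcal C$ and the one defined by $\mu$.

The latter is a pivotal Grothendieck-Verdier structure on $\mathsf{vect}$ [MW23, Section 4]. It is equivalent to the trivial one: the monoidal structure of $\mathsf{vect}$ is unique up to equivalence, a dualizing object is a line, and the identity functor has no non-trivial monoidal automorphism.

Open modular functors are determined by their cyclic associative algebras [MW25, Theorem 2.2]. The open sector of $\mathbf\Omega_V$ is the one determined by $\mathsf{Rep}(V)$ [MW26, Theorem 4.8]. Hence it is equivalent to the ind completion of the open sector of $\mathbf\Theta_V$. From now on, we suppress ind completions.

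It remains to treat circles. The category $\int_{\mathbb S^1}\mathsf{Rep}(V)$ is the colimit of the categories $\mathsf{Rep}(V)^{\boxtimes\ell}$ over embeddings $\varphi$ of $\ell\ge0$ intervals into the circle. Let $A_\varphi$ be the annulus with one parametrized circle and the intervals $\varphi$ on the other boundary component. Using the copairing of the circle category, we regard $\mathbf\Theta_V(A_\varphi)$ as a functor
$$j_\varphi:\mathsf{Rep}(V)^{\boxtimes\ell}\longrightarrow\overline{\mathsf{Rep}(V)}\boxtimes\mathsf{Rep}(V).$$
Inclusions of systems of intervals are realized by sewing on disks with parametrized intervals, and isotopies are realized by mapping classes. Since $\mathbf\Theta_V$ is a modular algebra, the $j_\varphi$ form a cocone. It defines $j$.

Choose such an embedding for each parametrized circle of $\Sigma$, and let $\Sigma_\varphi$ be the open surface in which the circles are replaced by these intervals. In the proof of [MW26, Theorem 5.4], $\mathbf\Omega_V(\Sigma;-)$ is defined by the cocone of the functors $\mathbf\Omega_V(\Sigma_\varphi;-)$. Now $\Sigma_\varphi$ is obtained by sewing the annuli $A_\varphi$ to $\Sigma$. Therefore
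$$\mathbf\Omega_V(\Sigma_\varphi;-)\cong\mathbf\Theta_V(\Sigma_\varphi;-)\cong\mathbf\Theta_V(\Sigma;-,j_\varphi-).$$
Since sewings are natural and commute, this is an isomorphism of cocones that respects $\mathsf{Map}(\Sigma)$ and the gluing of intervals. It induces the isomorphism in (3).

Finally, the excision of $\mathbf\Omega_V$ for two circles is defined by placing one interval on each and gluing these intervals. Under our isomorphism, it becomes the sewing of $\Sigma$ to the union of two annuli $A_\varphi$ along their intervals. This union is a punctured cylinder, so the second excision isomorphism is respected as well. ∎

**Corollary 6.4.** *For a connected surface of genus $g$ with $p\ge1$ punctures and no parametrized boundary, the value of $\mathbf\Omega_V$ is dual to the space of vacuum blocks of $V$ on any compact Riemann surface of genus $2g+p-1$.*

*Proof.* This is the genus of the double. Apply Theorem 6.3(2) and (3). ∎

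**Question 6.5.** Our construction does not use the projectively flat connection on the bundles of conformal blocks. Does its parallel transport agree, up to scalars, with that of Theorem 4.2 in every genus? We expect so, but have not proved it.

## 7 The triplet $\mathcal W_{2,3}$ at $c=0$

Theorems 6.1 and 6.3 apply to all triplets $\mathcal W_{p,q}$. For $\mathcal W_{2,3}$, even the chiral mapping class group representations are linear. We now show that the passage to a new bulk category is necessary in this example.

Let $\beta$ be the pairing on $\int_{\mathbb S^1}\mathsf{Rep}(V)$ given by the value of $\mathbf\Omega_V$ on the cylinder. Let $L:\mathsf{Rep}(V)\to\int_{\mathbb S^1}\mathsf{Rep}(V)$ be the functor induced by one interval. In this section, $\otimes$ denotes the fusion product of modules, and $m:\mathsf{Rep}(V)\boxtimes\mathsf{Rep}(V)\to\mathsf{Rep}(V)$ the corresponding functor.

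**Theorem 7.1.** *Suppose that $V$ has exactly one submodule $S$ other than $0$ and $V$, that $S\cong S'$, and that $S$ acts non-trivially on itself. Then $\beta$ is degenerate. In particular, $\mathbf\Omega_V$ has no extension without singularities that keeps $\int_{\mathbb S^1}\mathsf{Rep}(V)$ on the circle.*

For $\mathcal W_{2,3}$, there is a non-split sequence $0\to\mathcal W(2)\to\mathcal W_{2,3}\to\mathcal W(0)\to0$ with simple self-contragredient ends [GRW09]. Since $\mathcal W(2)$ contains the conformal vector, the hypotheses hold.

We need a preparation. Put $Q=V/S$, and call a module $M$ *torsion* if the action $S\otimes M\to M$ is zero. Then $Q\otimes M$ is the largest torsion quotient of $M$. The action $S\otimes S\to S$ is surjective, so $Q\otimes S=0$ and the torsion modules form a Serre subcategory. It is a tensor ideal closed under colimits, and it contains $Q$ and $Q'$. Let $\mathcal D$ be the quotient of $\mathsf{Rep}(V)$ by it.

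**Lemma 7.2.** *The fusion product descends to $\mathcal D$, where its unit $I$ is simple. If $Z\in\mathcal D\boxtimes\mathcal D$ satisfies $m(Z)\cong I$, then $Z$ is simple.*

*Proof.* We must show that tensoring with a module $W$ preserves maps $f:M\to N$ with torsion kernel and cokernel. For epimorphisms, and for the cokernel in general, this follows from right exactness.

If $f$ is a monomorphism, the action $S\otimes N\to N$ factors through $M$. The action of $S$ on $M\otimes W$ then factors through $S\otimes f\otimes W$, so $\ker(f\otimes W)$ is torsion. Thus the product descends. In $\mathcal D$, the object $I=V\cong S\cong V'$ is simple.

Let $M$ be a simple module that is not torsion. Then $Q\otimes M=0$, so the non-zero evaluation $M'\otimes M\to V'$ cannot have torsion image. It is therefore an epimorphism onto $I$ in $\mathcal D$. Consequently, $M\otimes N\ne0$ for all simple $M,N\in\mathcal D$.

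Now let $m(Z)\cong I$. By right exactness, the largest semisimple quotient of $Z$ is a single simple object $M\boxtimes N$, and $M\otimes N\cong I$. If $Z$ is not simple, it has a quotient $Z_2$ that is an extension of $M\boxtimes N$ by a simple object $M_1\boxtimes N_1$. Its class lies in
$$\big(\operatorname{Ext}^1(M,M_1)\otimes_{\mathbb C}\operatorname{Hom}(N,N_1)\big)\oplus\big(\operatorname{Hom}(M,M_1)\otimes_{\mathbb C}\operatorname{Ext}^1(N,N_1)\big).$$

Consider the connecting map from the first left derived functor of $m$ at $M\boxtimes N$ to $M_1\otimes N_1$. It depends additively on the extension class. It vanishes on both summands, because tensoring with the invertible objects $N$ and $M$ is exact. So $m(Z_2)$ has length at least two. But it is a quotient of $I$, a contradiction. ∎

*Proof of Theorem 7.1.* Suppose that $\beta$ is non-degenerate. The value of $\mathbf\Omega_V$ on the disk is then $\beta(u,-)$ for some object $u$. In particular, $\beta(u,LY)\cong\kappa(V,Y)$. Put $Z=j(u)$.

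The annulus with one parametrized circle and one interval doubles to a pair of pants. Theorem 6.3 therefore gives $\beta(u,LY)\cong\kappa(m(Z),Y)$, and hence
$$m(Z)\cong V.\tag{7.1}$$
For the same reason, $jLY$ pairs with $M\boxtimes N$ to $\kappa(Y\otimes M,N)$. Since $Q\otimes S=0$, this implies $(Q\boxtimes S)\otimes jLY=0$. The objects $LY$ generate $\int_{\mathbb S^1}\mathsf{Rep}(V)$ under colimits, so
$$(Q\boxtimes S)\otimes Z=0.\tag{7.2}$$

Write $\mathsf{Rep}(V)$ as the category of modules over a basic finite-dimensional algebra $A$, so that $Z$ is an $A\otimes_{\mathbb C}A$-module. Decompose $1=p+p'$ into orthogonal idempotents, where $p'$ belongs to the torsion simple modules. Then $\mathcal D$ is the category of $pAp$-modules. By (7.1) and Lemma 7.2, the module $(p\otimes p)Z$ is simple.

The largest quotient of $Z$ that is torsion in the first variable is $Z/(Ap\otimes1)Z$. By (7.2), it is also torsion in the second variable. Thus
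$$(1\otimes p)Z=(Ap\otimes p)Z.$$
For the submodule $Z_0=(Ap'\otimes Ap')Z$, we obtain
$$(p\otimes p)Z_0\subset(pAp'\otimes1)(1\otimes p)Z=(pAp'Ap\otimes p)Z=0,$$
because $pAp'Ap$ lies in the radical of $pAp$.

So $m(Z_0)$ is torsion. Since $V$ has no non-zero torsion submodule, the map $m(Z_0)\to m(Z)$ vanishes, and $m(Z/Z_0)\cong V$.

On the other hand, $p'\otimes p'$ annihilates $Z/Z_0$. This module therefore has no non-zero quotient that is torsion in both variables, i.e. $(Q\boxtimes Q)\otimes(Z/Z_0)=0$. It follows that
$$Q\cong Q\otimes Q\otimes m(Z/Z_0)=0,$$
a contradiction. ∎

**Question 7.3.** Do the singular correlators for $\mathcal W_{2,3}$ from [MW26, Section 9] extend to correlators for $\mathbf\Theta_V$ on all surfaces?
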